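\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\ve}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}
\title[Soliton resolution for truncated ZK equations]{Soliton resolution for three-dimensional Zakharov-Kuznetsov equations with a truncated nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the soliton resolution conjecture for a class of Zakharov-Kuznetsov (ZK) equations in $\R^3$ whose nonlinearity vanishes near zero. The class contains smooth truncations of the quadratic nonlinearity at an arbitrarily small amplitude. Every $H^2$ solution is, as $t\to+\infty$, the sum of finitely many solitons with constant speeds and of a free wave, up to an error which tends to zero in $H^1(\R^3)$. The result holds in continuous time and in the whole space, with no assumption of size, symmetry or genericity, and it uses no numerical computation. The main step is a Liouville theorem for nonradiating solutions that need not be compact: they are pure multi-solitons at both ends of time, with the same set of speeds.
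\end{abstract}

\maketitle

\section{Introduction}

This paper concerns large solutions of the generalized Zakharov-Kuznetsov equation
\begin{equation}\label{ZK}
\partial_tu+\partial_x\big(\Delta u+f(u)\big)=0,
\end{equation}
where $u(t,z)$ is real and $z=(x,y)\in\R\times\R^2$. For $f(u)=u^2$, this is the model of \cite{ZK} for ion-acoustic waves in a magnetized plasma. With $G(s)=\int_0^sf$, the flow preserves the mass and the energy
\[
M(u)=\int u^2dz,\qquad H(u)=\int\Big(\frac12|\nabla u|^2-G(u)\Big)dz .
\]

For subcritical powers, solitons are orbitally stable \cite{dB}. C\^ote, Mu\~noz, Pilod and Simpson \cite{CMPS} proved their asymptotic stability for the quadratic equation in dimension two. This was extended to dimension three in \cite{FHRY} and to sums of solitons in \cite{PV}. These theorems treat solutions close to solitons, describe them only in half-spaces such as $x>\beta t$, and rest on spectral conditions checked numerically. The dynamics in the remaining region is raised as a question in \cite{CMPS}.

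The soliton resolution conjecture predicts that a solution of any size splits into solitons and radiation. For ZK it is supported by simulations \cite{KRS}, and some local decay of large solutions is proved in \cite{MMPP}. We establish the conjecture when the nonlinearity is switched off at small amplitude:
\begin{itemize}
\item[(H1)] $f\in C^\infty(\R)$, $f\ge0$, $|f'(s)|\le C|s|$, and $f=0$ on $[-a,a]$ for some $a>0$.
\end{itemize}

\subsection{The elliptic problem}
A soliton of speed $c>0$ is a solution $Q(x-ct,y)$, where $Q\in H^1\setminus\{0\}$ solves
\begin{equation}\label{E}
-\Delta Q+cQ=f(Q).
\end{equation}
By (H1), $Q$ is positive and $\max Q>a$. It is radially decreasing about some point \cite{GNN}. We assume:
\begin{itemize}
\item[(H2)] The solitons form, up to translations, a single $C^1$ curve $c\mapsto Q_c\in H^1$ of radial functions, defined on an open interval. The function $M(Q_c)$ is not constant on any subinterval.
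\end{itemize}
Equation \eqref{E} gives
\begin{equation}\label{HM}
\frac{d}{dc}H(Q_c)=-\frac c2\,\frac d{dc}M(Q_c).
\end{equation}
We do not require the solitons to be stable. Appendix \ref{A} gives a simple criterion for (H2). It applies, for every $a>0$, to
\begin{equation}\label{fa}
f_a(s)=s^2\exp\Big(-\frac a{|s|-a}\Big)\ \text{ for }|s|>a,\qquad f_a(s)=0\ \text{ for }|s|\le a .
\end{equation}
Note that $f_a(s)\to s^2$ as $a\to0$.

\subsection{Statement of the results}
We assume (H1) and (H2) throughout, and write $U(t)=e^{-t\partial_x\Delta}$ and $e_1=(1,0,0)$.

\begin{theorem}[Soliton resolution]\label{T1}
For every $u_0\in H^2(\R^3)$, equation \eqref{ZK} has a unique solution $u\in C(\R:H^2)$ with $u(0)=u_0$. There exist $N\ge0$, speeds $c_1,\dots,c_N>0$, $C^1$ curves $\rho_1,\dots,\rho_N$ in $\R^3$ and $u_+\in H^1$ such that, as $t\to+\infty$,
\begin{equation}\label{res}
\begin{gathered}
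\Big\|u(t)-\sum_{j=1}^NQ_{c_j}(\cdot-\rho_j(t))-U(t)u_+\Big\|_{H^1(\R^3)}\to0,\\
\rho_j'(t)\to c_je_1,\qquad |\rho_i(t)-\rho_j(t)|\to\infty\quad(i\ne j).
\end{gathered}
\end{equation}
\end{theorem}

When \eqref{res} holds we say that $u$ \emph{resolves} at $+\infty$. Since $u(-t,-z)$ also solves \eqref{ZK}, every solution resolves at $-\infty$ as well.

A solution $w\in L^\infty(\R:H^1)$ is \emph{nonradiating} if $U(-t)w(t)\rightharpoonup0$ in $L^2$ as $t\to\pm\infty$. Theorem \ref{T1} rests on a description of all such solutions.

\begin{definition}
A solution is \emph{elastic} if either it is a soliton, or it resolves at $+\infty$ and at $-\infty$ with zero radiation terms and with the same set of speeds, this set having at least two elements.
\end{definition}

\begin{theorem}[Liouville property]\label{T2}
Every nonzero nonradiating solution is elastic. In particular, a nonzero solution $w\in L^\infty(\R:H^1)$ whose orbit is precompact in $L^2$ up to translations is a soliton.
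\end{theorem}

\begin{remark}
Theorem \ref{T2} excludes breathers of every size and velocity, including those which would travel with the radiation. It does not say whether nontrivial elastic collisions exist.
\end{remark}

\begin{remark}
By \eqref{res},
\[
M(u_0)=\sum M(Q_{c_j})+M(u_+),\qquad H(u_0)=\sum H(Q_{c_j})+\tfrac12\|\nabla u_+\|_{L^2}^2 .
\]
Thus negative energy forces at least one soliton, and data of mass below $\inf_cM(Q_c)$ scatter.
\end{remark}

\begin{remark}
The truncation is essential to the proof, and the estimates are not uniform as $a\to0$. We do not obtain the conjecture for $f(u)=u^2$ itself. Also, the data are taken in $H^2$, although the convergence is in $H^1$.
\end{remark}

\noindent{\bf About the proofs. Comparison with previous results.}
Soliton resolution is known for several integrable equations, see e.g. \cite{ES,GGM}, and for radial energy-critical waves \cite{DKM,JL}. For nonradial waves it holds along a sequence of times \cite{DJKM}; see \cite{CHS,Conf} for recent work on the continuous-time problem. Attraction to a soliton is known for models of a particle coupled to a field \cite{KK}. We know of no earlier result like Theorem \ref{T1} for an equation of KdV type in several dimensions.

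Our starting point is that of Tao \cite{Tao} for Schr\"odinger equations: an integrable dispersive estimate forces the asymptotic profiles of a solution to be nonradiating. As explained there, two obstacles remain. One must classify the profiles, and one must exclude an endless sequence of interactions between them.

For the classification, we first show that the region $|w|\ge a$ moves to the right. This uses $f\ge0$ and analytic continuation along the complex level sets of the dispersion relation, whose irreducibility plays the same role as in \cite{KV}. Next, away from that region, the $x$-moments of $w$ are polynomials in $t$, in the manner of Helgason's moment conditions \cite{He}. The Laplace transform of $w$ in $x$ solves a heat equation with a nonnegative source. Together these two facts determine the asymptotic speeds.

For the interactions, we use monotonicity formulas for the mass and the energy, as in \cite{MM,MMT,CMPS}. By \eqref{HM}, a soliton cannot lose both quantities while moving along its branch. Its speed is therefore frozen between collisions, and an ordering argument bounds the number of collisions. An induction on the mass combines the two parts.

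Section \ref{S2} introduces the profiles. Sections \ref{S3} and \ref{S4} contain the rigidity results, and Section \ref{S5} treats the interactions. The theorems are proved in Section \ref{S6}.

\section{Nonradiating solutions}\label{S2}

The frequency variable is $k=(\xi,\eta)$, so that $U(t)$ has symbol $e^{it\xi|k|^2}$. For a solution $u$ we set
\[
F=f(u),\qquad Z(u)=\{(t,z):|u(t,z)|\ge a\}.
\]
The equation is linear outside $Z(u)$. Subsequences are extracted without further comment.

\subsection{The Cauchy problem}
Let $\Pi_\lambda$ be the Littlewood-Paley projection on $|k|\sim\lambda$.

\begin{lemma}
For any interval $I$, any $\lambda\ge1$, and any $u$ with $\sup_s\|u(s)\|_{H^1}\le K$,
\begin{gather}
\|\partial_xU(t)g\|_{L^\infty}\lesssim|t|^{-4/3}\|g\|_{L^1},\label{disp}\\
\Big\|\int_IU(t-s)\partial_xg(s)ds\Big\|_{L^2}\lesssim\|g\|_{L^1_xL^2_{y,s}},\label{kato}\\
\int\|\Pi_\lambda U(t-s)\partial_xf(u(s))\|_{L^\infty}ds\lesssim_K\lambda^{-3/10}.\label{hold}
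\end{gather}
\end{lemma}

\begin{proof}
After integration in $\eta$, the kernel of $\partial_xU(t)$ is a constant times $t^{-1}\int e^{i\phi}d\xi$, with $\phi=x\xi+t\xi^3-|y|^2/(4t\xi)$ (compare \cite{LS}). Since $|\phi'''|\ge6|t|$, van der Corput's lemma gives \eqref{disp}.

The change of variable $\tau=\xi|k|^2$ and Plancherel's theorem give $\|\partial_xU(t)g\|_{L^\infty_xL^2_{y,t}}\lesssim\|g\|_{L^2}$. Estimate \eqref{kato} is the dual bound.

By interpolation, $\Pi_\lambda\partial_xU(t)$ maps $L^{10/9}$ to $L^{10}$ with norm $\lesssim\lambda^{1/5}\min(\lambda^{16/5},|t|^{-16/15})$. The time integral of this norm is $\lesssim\lambda^{2/5}$. Moreover $\|\nabla f(u)\|_{L^{10/9}}\lesssim\|u\|_{L^{5/2}}\|\nabla u\|_{L^2}$. Bernstein's inequality now gives \eqref{hold}.
\end{proof}

\begin{lemma}\label{cauchy}
For $u_0\in H^2$ there is a unique solution $u\in C(\R:H^2)$. It conserves $M$ and $H$, is bounded in $H^1$, and is bounded and uniformly H\"older continuous on $\R^4$.
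\end{lemma}

\begin{proof}
If $T$ is small and $u$ is close to $U(t)u_0$ in $C([-T,T]:H^2)$, then $f(u)$ is supported in a fixed ball. Hence \eqref{kato} gives a contraction, and also uniqueness. The conservation laws follow by mollification. They bound the $H^1$ norm, because $|G(s)|\lesssim|s|^3$. Duhamel's formula and \eqref{hold} give uniform H\"older bounds in space. These imply H\"older bounds in time, since $\partial_tu$ is bounded in $H^{-2}$.

For a smooth cutoff $\chi$ and $R\ge1$ we have $|\frac d{dt}\int\chi(z/R)u^2|\lesssim1/R$. With the H\"older bound, this shows that
\begin{equation}\label{tight}
u(t,z)\to0\ \text{ as }|z|\to\infty,\ \text{ uniformly for bounded }t .
\end{equation}
So on a bounded time interval $F$ is supported in a fixed ball. By \eqref{kato}, the bound $\|f(u)\|_{H^2}\lesssim\|u\|_{H^2}$ and Gronwall's lemma, $u$ has a limit in $H^2$ at any finite endpoint of its lifespan. It is therefore global.
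\end{proof}

The mass bound and the H\"older bound also show that each time slice of $Z(u)$ is covered by a bounded number of unit balls.

\subsection{Profiles}
Fix $K$, and let $\N$ be the set of nonradiating solutions with $\sup_t\|w(t)\|_{H^1}\le K$. Constants may depend on $K$. Being nonradiating means that
\begin{equation}\label{NR}
w(t)=-\int_{-\infty}^tU(t-s)\partial_xF(s)ds=\int_t^{+\infty}U(t-s)\partial_xF(s)ds .
\end{equation}
By \eqref{disp}, these integrals converge absolutely when tested against a Schwartz function.

By \eqref{hold}, the elements of $\N$ are uniformly bounded and H\"older continuous. They conserve the mass and satisfy \eqref{tight}, as above. The set $\N$ is invariant under translations and under $w\mapsto w(-t,-z)$. By dominated convergence in \eqref{NR}, it is compact for locally uniform convergence. If $w\in\N\setminus\{0\}$, then $F\not\equiv0$, so $M(w)\ge\mu_0$ for some fixed $\mu_0>0$.

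\begin{lemma}\label{prof}
Let $u$ be as in Lemma \ref{cauchy}, with $H^1$ norm at most $K$, and let $t_n\to+\infty$. There are finitely many \emph{profiles} $w^j\in\N\setminus\{0\}$ and points $z_n^j=(x_n^j,y_n^j)$ such that $|z^i_n-z^j_n|\to\infty$ for $i\ne j$, $\sum M(w^j)\le M(u)$, and the \emph{remainder}
\[
r_n(t)=u(t_n+t)-\sum_jw^j(t,\cdot-z_n^j)
\]
tends to zero in $L^\infty(\R^3)$, uniformly for bounded $t$.
\end{lemma}

\begin{proof}
By \eqref{disp}, $U(-t)u(t)$ has a weak limit $g$ as $t\to+\infty$. Thus
\[
u(t)=U(t)u_0-\int_0^tU(t-s)\partial_xF\,ds=U(t)g+\int_t^\infty U(t-s)\partial_xF\,ds .
\]
Any translates of $U(t_n)u_0$ and of $U(t_n)g$ tend weakly to zero. Hence every locally uniform limit of $u(t_n+\cdot,z_n+\cdot)$ satisfies \eqref{NR}. As long as the remainder does not tend to zero, we extract one more nonzero limit. Each extraction takes at least the mass $\mu_0$, so the process stops.
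\end{proof}

\subsection{Tracks}
\begin{lemma}\label{track}
There is $A>1$ such that, for $w\in\N$ and $(t,z)\in Z(w)$, the integral of $F$ over each of the two sets $\{1\le\pm(t'-t)\le A,\ |z'-z|\le A\}$ is at least $1/A$.
\end{lemma}

\begin{proof}
Otherwise, by compactness and symmetry, some $w\in\N$ has $|w(0,0)|\ge a$ and $F=0$ for $t\ge1$. Then $w(1)=0$ by \eqref{NR}, which contradicts the conservation of mass.
\end{proof}

A \emph{track} of $w$ is an $A$-Lipschitz curve $\gamma=(\gamma_x,\gamma_y):\R\to\R^3$ whose graph meets $Z(w)$ during every closed time interval of length $A$. By Lemma \ref{track}, every point of $Z(w)$ lies on a track. Also, over a long time interval $I$, the integral of $F$ within a bounded distance of a track is $\gtrsim|I|$. Finally, \eqref{tight} gives $|z|\le C_w+A|t|$ on $Z(w)$.

\section{Liouville property for localized solutions}\label{S3}

We write $w_\sigma(t,y)=\int e^{\sigma x}w(t,x,y)dx$, and similarly $F_\sigma$. When $w_\sigma$ is defined, it solves
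\begin{equation}\label{heat}
\partial_tw_\sigma=\sigma(\Delta_y+\sigma^2)w_\sigma+\sigma F_\sigma .
\end{equation}

\begin{proposition}\label{rigid}
Let $w\in\N\setminus\{0\}$. Assume that $|y|=o(|t|)$ on $Z(w)$ as $|t|\to\infty$, and that $\|e^{2\sigma_0|x|}w(t)\|_{L^2}$ is locally bounded in $t$ for some $\sigma_0>0$.
\begin{itemize}
\item[(i)] There is $R$ such that $F=0$ for all $t$, $x$ and $y\in\OO=\{|y|>R\}$.
\item[(ii)] For each $s\in\R$, $w_{s/t}(t)$ has the same limit in $L^2(\OO)$ as $t\to+\infty$ and as $t\to-\infty$.
\item[(iii)] If $c\in\R$ and $\|e^{2\sigma_0|x-ct|}w(t)\|_{L^2}\le C_\ve e^{\ve|t|}$ for all $\ve>0$, then $c>0$ and $w$ is a soliton of speed $c$.
\end{itemize}
\end{proposition}

\begin{proof}
Expand $w_\sigma=\sum_{n\ge0}\sigma^nm_n(t,y)$. Cauchy's estimate gives
\[
\|m_n(t)\|_{L^2}\lesssim\sigma_0^{-n}\|e^{2\sigma_0|x|}w(t)\|_{L^2}.
\]
Suppose that $F=0$ for $|t|\le T$ and $y$ in an open set. There, \eqref{heat} reads $\partial_tm_n=\Delta_ym_{n-1}+m_{n-3}$, with $m_n=0$ for $n<0$. Hence $m_n$ is a polynomial in $t$ of degree at most $n$. We shall use Bernstein's inequality for such a polynomial $m$:
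\begin{equation}\label{bern}
\|m(t)\|\le\big(3\max(1,|t|/T)\big)^n\sup_{[-T,T]}\|m\|,\qquad t\in\C .
\end{equation}
Set $s_0=\sigma_0/6$.

\smallskip\noindent\emph{Proof of (i).} Choose $R_1$ such that $F=0$ for $|t|\le1$, $|y|>R_1$. For $|y|>R_1$, let $\tilde m_n$ be the polynomial that agrees with $m_n$ for $|t|\le1$. By \eqref{bern}, the series
\[
\Theta(s,\sigma)=\sum_n\sigma^n\tilde m_n(s/\sigma)
\]
converges and is bounded in $L^2(|y|>R_1)$ for $|s|,|\sigma|\le s_0$. It solves $\partial_s\Theta=(\Delta_y+\sigma^2)\Theta$.

Let $T$ be large and $\sigma=s_0/T$. Let $Y=o(T)$, $Y\ge R_1+1$, bound $|y|$ on $Z(w)\cap\{|t|\le T\}$. For $0\le s\le s_0$ and $|y|>R_1$, put $D(s)=w_\sigma(s/\sigma)-\Theta(s,\sigma)$. Then
\[
\partial_sD=(\Delta_y+\sigma^2)D+F_\sigma(s/\sigma),\qquad D(0)=0,\qquad D=0\ \text{ for }|y|>Y .
\]
The last property holds because $m_n=\tilde m_n$ for $|t|\le T$, $|y|>Y$. Also $D$ is bounded in $L^2$ uniformly in $T$, by \eqref{heat} and the bound $|\sigma x|\lesssim1$ on the support of $F$.

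Let $\chi(y)\ge0$ vanish near $|y|\le R_1$ and equal $1$ for $|y|\ge R_1+1$. Let $\theta\in\R^2$ be a unit vector and $\kappa\ge1$. Testing the equation against $\chi\varphi$, with $\varphi=e^{\kappa\theta\cdot y-(\kappa^2+\sigma^2)s}$, gives
\[
\int_0^{s_0}\!\!\int\chi\varphi\,F_\sigma(s/\sigma)\,dy\,ds\lesssim Ye^{\kappa Y-\kappa^2s_0}+\kappa e^{\kappa(R_1+1)} .
\]
Take $\kappa=\max(2Y/s_0,\sqrt T)$. Then the first term on the right is bounded, and $\kappa^2/T+\log T=o(\kappa)$.

Suppose that $F>0$ at a point with $t>0$ and $|y|>R_1+2$, and choose $\theta=y/|y|$. Since $F\ge0$, the left-hand side is $\gtrsim T^{-1}e^{\kappa(R_1+2)-C\kappa^2/T}$. This is a contradiction as $T\to\infty$. Negative times follow by symmetry.

\smallskip\noindent\emph{Proof of (ii).} On $\OO$, the $m_n$ are now polynomials for all $t$. Each term of $w_{s/t}(t)=\sum s^nm_n(t)/t^n$ has a limit as $|t|\to\infty$. For $s\neq0$, apply \eqref{bern} with $T=|s|/s_0$. It bounds the $n$-th term by $C_s2^{-n}$ for $|t|\ge T$, and the claim follows.

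\smallskip\noindent\emph{Proof of (iii).} Let $\tilde w(t,z)=w(t,z+cte_1)$, so that $\tilde w_\sigma=e^{-\sigma ct}w_\sigma$. On $\OO$, its $n$-th Taylor coefficient in $\sigma$ is again a polynomial of degree at most $n$ in $t$. By \eqref{bern} with $T=|t|$, this coefficient is bounded by $C_\ve e^{\ve|t|}(3/\sigma_0)^n$ for $t\in\C$. Hence, for $|\sigma|\le s_0$, the map $t\mapsto\tilde w_\sigma(t)\in L^2(\OO)$ is entire of exponential type zero.

For imaginary $\sigma$ and real $t$, its norm is at most $\|\tilde w(t)\|_{L^1_xL^2_y}\lesssim(1+|t|)^{1/2}$. To see this, split at $|x|=C(1+|t|)$. An entire function of type zero with such a bound is constant. By analyticity in $\sigma$, $\tilde w$ does not depend on $t$ for $y\in\OO$.

Fix $h\in\R$. The function $\Gamma(t)=\tilde w(t+h)-\tilde w(t)$ is supported in $|y|\le R$. It solves $\partial_t\Gamma+\partial_x(\Delta\Gamma+V\Gamma)=0$ with $V$ bounded. Put $g=e^{\sigma_0x-\sqrt{1+t^2}}\,\Gamma\in L^2(\R^4)$. Take the Fourier transform of its equation in $(t,x,y_2)$, and divide by $i\xi-\sigma_0$. We obtain
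\[
(\partial_{y_1}^2-b^2)\hat g=\hat\ell,\qquad \|e^{\kappa y_1}\ell\|_{L^2}\le C\|e^{\kappa y_1}g\|_{L^2}.
\]
Here $b\in\C$ depends on the frequency, $\operatorname{Re}b\ge0$, and $C$ does not depend on $\kappa>0$.

For $\phi$ supported in $[-R,R]$ and $\zeta\in\C$, one has $\|(\partial_{y_1}-\zeta)\phi\|_{L^2}\ge\max(|\operatorname{Re}\zeta|,\frac1{2R})\|\phi\|_{L^2}$. Apply this to both factors of $(\partial_{y_1}-\kappa-b)(\partial_{y_1}-\kappa+b)$. We get $\|e^{\kappa y_1}g\|_{L^2}\le2RC\kappa^{-1}\|e^{\kappa y_1}g\|_{L^2}$, so $g=0$.

Thus $\tilde w$ is stationary and solves \eqref{E}. If $c<0$, then $-c$ is a positive eigenvalue of $-\Delta-f(\tilde w)/\tilde w$. This is impossible for a bounded, compactly supported potential \cite{Ka}. If $c=0$, the Fourier transform of $\tilde w$ is $\hat F/|k|^2$ with $\hat F(0)>0$, which is not in $L^2$. Hence $c>0$.
\end{proof}

\section{Direction of propagation and asymptotic speeds}\label{S4}

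\subsection{Solutions concentrated along a line}
We need two classical facts from complex analysis.

First, let $g$ be holomorphic on a disc of radius $r$ with real center $\zeta_0$. Then
\begin{equation}\label{im}
|g|\le B/|\im\zeta|\quad\Longrightarrow\quad|g|\lesssim B/r\ \text{ for }|\zeta-\zeta_0|\le r/2 .
\end{equation}
This is the maximum principle for $(r^2-(\zeta-\zeta_0)^2)g$. The second fact goes back to Hartogs.

\begin{lemma}\label{hart}
Let $P$ be a polynomial on $\C^3$ and let $W$ be holomorphic on $\{\im P\ne0\}$. Let $\omega\in\R$, and let $\Sigma$ be a connected component of $\{P=\omega,\ \nabla P\ne0\}$. If $W$ extends holomorphically near one point of $\Sigma$, then it does so near every point of $\Sigma$.
\end{lemma}

\begin{proof}
It is enough to work in local coordinates $(P,\zeta)$, with $\zeta$ in a polydisc that contains a point $\zeta_0$ of extension. For small $\delta$, expand $W=\sum b_n(\zeta)(P-\omega-i\delta)^n$. The upper regularization of $\limsup\frac1n\log|b_n|$ is plurisubharmonic and at most $-\log\delta$. The inequality is strict near $\zeta_0$, hence everywhere by the maximum principle. By Hartogs' lemma \cite{Ho}, the series converges normally near each point $(\omega,\zeta)$. The same holds for the expansion at $\omega-i\delta$. The two extensions agree near $(\omega,\zeta_0)$, and so they coincide.
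\end{proof}

\begin{proposition}\label{line}
Let $w\in\N\setminus\{0\}$ and $v=(c,v_y)\in\R^3$. If $|z-vt|=o(|t|)$ on $Z(w)$, then $v_y=0$ and $c>0$.
\end{proposition}

\begin{proof}
In this proof, $w$ and $F$ denote $w(t,z+vt)$ and $F(t,z+vt)$. Thus $|z|\le\ve|t|+R_\ve$ on the support of $F$, for every $\ve>0$. For $k\in\C^3$, let $P(k)=\xi\,k\cdot k+v\cdot k$ and define
\begin{equation}\label{W}
W(t,k)=\begin{cases}
\ \ i\xi\int_t^{+\infty}e^{i(t-s)P(k)}\hat F(s,k)ds&\text{if }\im P(k)<0,\\[2pt]
-i\xi\int_{-\infty}^te^{i(t-s)P(k)}\hat F(s,k)ds&\text{if }\im P(k)>0 .
\end{cases}
\end{equation}
The function $W=W(0,\cdot)$ is holomorphic on $\{\im P\ne0\}$.

\smallskip\noindent\emph{Step 1: extension near real points.} Let $k_0\in\R^3$ with $\nabla P(k_0)\ne0$. Take $k$ real and near $k_0$, and take $\theta$ small in a narrow cone around $\pm\nabla P(k_0)$. Then $\pm\im P(k+i\theta)\gtrsim|\theta|$, and so $|W(k+i\theta)|\lesssim|\theta|^{-1}$.

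Test $W(\cdot+i\theta)$ against a smooth function supported near $k_0$. For large $|s|$, we have $|z+s\nabla P|\gtrsim|s|$ on the support of $F$. Two integrations by parts in $k$ therefore bound the integrand in $s$ by $Cs^{-2}$, uniformly in $\theta$. By dominated convergence and \eqref{NR}, both boundary values of $W$ equal $\hat w(0)$ as distributions. By the edge-of-the-wedge theorem \cite{Ru}, $W$ extends holomorphically near $k_0$, and it equals $\hat w(0)$ at real points.

\smallskip\noindent\emph{Step 2: $v_y=0$.} For $\kappa\in\R^3$, put $q(\kappa)=\kappa_1|\kappa|^2-v\cdot\kappa$. When $q(\kappa)>0$,
\begin{equation}\label{pos}
W(i\kappa)=-\kappa_1\int_0^\infty\!\!\int e^{\kappa\cdot z-q(\kappa)s}F\,dz\,ds .
\end{equation}
Suppose $v_y\ne0$. Then $W$ is holomorphic near $0$ by Step 1. Moreover, there is a small $\kappa$ with $q(\pm\kappa)=0$, $\nabla q(\pm\kappa)\ne0$ and $\kappa_1\ne0$. Approach $\pm\kappa$ from the side $q>0$. Fatou's lemma gives $\int_0^\infty\!\int e^{\pm\kappa\cdot z}F<\infty$. Hence $\int_0^\infty\!\int F<\infty$, contrary to Lemma \ref{track}.

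\smallskip\noindent\emph{Step 3: global extension.} Now $P=\xi(k\cdot k+c)$. Suppose $c\le0$. For real $\omega\ne0$, the cubic $\{P=\omega\}$ is irreducible. Indeed, it would otherwise contain a plane, necessarily of the form $\xi=$ constant, and this forces $\omega=0$. So its regular part is connected, and it contains real points (take $|\eta|$ large).

The regular part of $\{P=0\}$ has two components, one in $\{\xi=0\}$ and one in $\{k\cdot k=-c\}$. The first contains real points, and so does the second if $c<0$. The critical set of $P$ has codimension two and is removable. By Step 1 and Lemma \ref{hart}, $W$ is entire if $c<0$, and it is holomorphic outside $\{k\cdot k=0\}$ if $c=0$.

\smallskip\noindent\emph{Step 4: $c\ne0$.} Let $c=0$ and $\kappa\in\R^2\setminus\{0\}$. Use \eqref{pos} at the point $(\sigma,\kappa)$ and let $\sigma\downarrow0$. Since $x=o(s)$ on the support of $F$, we obtain
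\begin{equation}\label{abel}
\limsup_{\sigma\downarrow0}\ \sigma\int_0^\infty e^{-2\sigma|\kappa|^2s}\int e^{\kappa\cdot y}F\,dz\,ds\le|W(0,0,i\kappa)|,
\end{equation}
where $W(0,0,i\kappa)$ is the value at $t=0$, $\xi=0$, $\eta=i\kappa$. The same bound holds for negative times. Inserting these bounds in \eqref{W} gives $|W|\lesssim|\im\xi|^{-1}$ for $\eta=i\kappa$ and $\xi$ near $|\kappa|$. By \eqref{im}, the singularity at $\xi=|\kappa|$ is at most a simple pole.

Let $B=(k\cdot k)W$, and use the local coordinates $(k\cdot k,\eta)$ near such a point. The negative Laurent coefficients of $B$ are holomorphic in $\eta$ and vanish for $\eta\in i\R^2$. They therefore vanish identically. By Lemma \ref{hart}, $B$ is entire.

Now add \eqref{abel} for $\kappa$ and $-\kappa$, and use $\int_0^T\!\int F\gtrsim T$. This gives $|B(0,i\kappa)|+|B(0,-i\kappa)|\gtrsim1$, uniformly in $\kappa$. Thus $B(0)\ne0$, and $\hat w(0)=B/|k|^2$ is not in $L^2$. This is a contradiction.

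\smallskip\noindent\emph{Step 5: $c$ is not negative.} Let $c<0$. The function
\begin{equation}\label{Wt}
W(t,k)=e^{itP}W(0,k)-i\xi\int_0^te^{i(t-s)P}\hat F(s,k)ds
\end{equation}
is entire, and it equals $\hat w(t,k)$ for real $k$. There is $k_*$ such that $|\im P(k+i\sigma e_1)|\ge|\sigma||k|^2/2$ for real $|k|\ge k_*$ and $|\sigma|\le2$. By \eqref{W} and \eqref{im}, $W(t,k+i\sigma e_1)$ is bounded for real $k$ and $|\sigma|\le1$. Shifting the contour shows that $W(t,\cdot\pm ie_1)$ is the Fourier transform of $e^{\pm x}w(t)$.

Its $L^2$ norm is at most $C_\ve e^{\ve|t|}$. For $|k|\ge k_*$, this follows from \eqref{W}, Plancherel's theorem and $\|e^{\pm x}F(s)\|_{L^2}\le C_\ve e^{\ve|s|}$. For $|k|\le k_*$, use \eqref{Wt} where $|\im P|\le\ve/2$, and \eqref{W} elsewhere. Proposition \ref{rigid}(iii) now gives $c>0$, a contradiction.
\end{proof}

\subsection{All tracks move to the right}
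\begin{corollary}\label{right}
There are $\beta>0$ and $C$ such that every track of every $w\in\N$ satisfies
\[
\gamma_x(t)-\gamma_x(s)\ge\beta(t-s)-C\qquad(s\le t).
\]
Moreover, $|\gamma_y(t)-\gamma_y(s)|=o(t-s)$ uniformly as $t-s\to\infty$.
\end{corollary}

\begin{proof}
Let $\Omega$ be the set of pairs $(w,\gamma)$, where $w\in\N$ and $\gamma$ is a track of $w$ with $\gamma(0)=0$. It is a compact metric space, and it carries the continuous flow
\[
T_t(w,\gamma)=\big(w(t+\cdot,\gamma(t)+\cdot),\ \gamma(t+\cdot)-\gamma(t)\big).
\]
Take an ergodic probability measure, and let $v$ be the mean of $\gamma(1)$. Almost surely, $\gamma(t)/t\to v$ as $|t|\to\infty$.

The function $\varrho=\max\{|z|:(t,z)\in Z(w),\ |t|\le A\}$ is finite and measurable. Following tracks shows that $|\varrho\circ T_t-\varrho|\le C$ for $|t|\le1$. By Birkhoff's theorem, $\varrho\circ T_n/n$ converges almost surely as $n\to\pm\infty$. The limit is zero, because this sequence tends to zero in probability. So Proposition \ref{line} applies, and $v\in(0,\infty)e_1$.

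By ergodic decomposition, the means of $\gamma(1)$ under all invariant probability measures form a compact subset of $(0,\infty)e_1$. If $\tau_n\to\infty$ and $(w_n,\gamma_n)\in\Omega$, any limit of $\gamma_n(\tau_n)/\tau_n$ is such a mean, by the Krylov-Bogolyubov construction. The corollary follows.
\end{proof}

For $w\in\N\setminus\{0\}$, let $X^+(t)$ and $X^-(t)$ be the largest and the smallest value of $x$ on $Z(w)\cap\{|t'-t|\le A\}$. By Corollary \ref{right},
\begin{equation}\label{X}
X^\pm(t)-X^\pm(s)\ge\beta(t-s)-C\qquad(s\le t).
\end{equation}

\begin{lemma}\label{decay}
Let $4\sigma_0^2=\beta/2$. Every $w\in\N\setminus\{0\}$ belongs to $C(\R:H^2)$ and satisfies
\[
\|e^{2\sigma_0(x-X^+(t))}w(t)\|_{L^2}+\|e^{2\sigma_0(X^-(t)-x)}w(t)\|_{L^2}\le C .
\]
\end{lemma}

\begin{proof}
Let $\sigma=2\sigma_0$ and $\tau>0$. The symbol of $e^{\sigma x}U(\tau)e^{-\sigma x}$ has modulus $e^{-\tau\sigma(3\xi^2+|\eta|^2-\sigma^2)}$. Hence the first formula in \eqref{NR} gives
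\[
\|e^{\sigma x}w(t)\|_{H^{r+3/4}}\lesssim\int_0^\infty(1+\tau^{-7/8})e^{\sigma^3\tau}\|e^{\sigma x}F(t-\tau)\|_{H^r}d\tau .
\]
For $r=1$, \eqref{X} bounds the right-hand side by $Ce^{\sigma X^+(t)}$. Since $w$ is bounded, the composition estimate on unit cubes gives $\|e^{\sigma x}F\|_{H^{7/4}}\lesssim\|e^{\sigma x}w\|_{H^{7/4}}$. We may then repeat the argument with $r=7/4$. The weight $e^{-\sigma x}$ is treated by symmetry. In particular, $w$ is locally bounded in time with values in $H^{5/2}$, and so it is continuous in $H^2$.
\end{proof}

\subsection{Conservation of the speeds}
\begin{proposition}\label{speeds}
Let $w\in\N\setminus\{0\}$.
\begin{itemize}
\item[(i)] Either $w$ is a soliton, or $X^+(t)-X^-(t)\gtrsim|t|$ for large $|t|$.
\item[(ii)] If $w$ resolves at $+\infty$ and at $-\infty$ with zero radiation terms, then the two sets of speeds are equal.
\end{itemize}
\end{proposition}

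\begin{proof}
Proposition \ref{rigid} applies, by Corollary \ref{right} and Lemma \ref{decay}. Let $\sigma>0$ be small. Integrating \eqref{heat} from $-\infty$, with the help of \eqref{X} and Lemma \ref{decay}, we find
\begin{equation}\label{lap}
w_\sigma(t)=\int_0^\infty e^{s(\Delta_y+\sigma^2)}F_\sigma(t-s/\sigma)\,ds .
\end{equation}
We claim that, uniformly in $t$ and $\sigma$,
\begin{equation}\label{two}
C^{-1}e^{\sigma X^+(t)}\le\|w_\sigma(t)\|_{L^2(\OO)}\le Ce^{\sigma X^+(t)} .
\end{equation}
The upper bound follows from \eqref{X}. For the lower bound, note that the integrand in \eqref{lap} is nonnegative. Keep only $1\le s\le2$, and apply Lemma \ref{track} along a track through the point that defines $X^+(t)$. The heat kernel is bounded below from $\{|y|\le R\}$ to $\{R<|y|<R+1\}$ at these times, and \eqref{two} follows. By symmetry, \eqref{two} holds for small $\sigma<0$ with $X^-$ in place of $X^+$.

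\smallskip\noindent\emph{Proof of (i).} Let $\Lambda(s)$ be the norm of the limit in Proposition \ref{rigid}(ii). Let $\ell$ be a limit point of $X^+(t)/t$ at $+\infty$, or of $X^-(t)/t$ at $-\infty$. Taking $\sigma=s/t$ in \eqref{two} gives $|\log\Lambda(s)-s\ell|\le C$ for all $s>0$. Hence all such $\ell$ equal one number $c_{\max}$. In the same way, with $s<0$, $X^-(t)/t$ at $+\infty$ and $X^+(t)/t$ at $-\infty$ tend to one number $c_{\min}\le c_{\max}$.

If $c_{\min}=c_{\max}$, then $w$ is a soliton by Lemma \ref{decay} and Proposition \ref{rigid}(iii). Otherwise the second alternative holds.

\smallskip\noindent\emph{Proof of (ii).} Let $m(y)=\int w(0,x,y)dx$. Let $c_j$ and $\rho_j=(x_j,y_j)$ describe $w$ at $-\infty$, and put $n_j=\int f(Q_{c_j})dx$. The functions $n_j$ are nonnegative, nonzero and compactly supported. The curves $y_j$ are bounded, by Proposition \ref{rigid}(i). By the H\"older bound, the convergence in \eqref{res} is also uniform. Since $x_j(t)=c_jt+o(t)$, formula \eqref{lap} gives, as $\sigma\downarrow0$,
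\[
m=\sum_j\int_0^\infty e^{s(\Delta_y-c_j)}\,n_j\big(\cdot-y_j(-s/\sigma)\big)ds+o(1)\quad\text{in }L^2 .
\]
Put $\sigma=e^{-l}$ and average over $l\in[0,l_0]$. Along a sequence $l_0\to\infty$, the averages of the Dirac masses at $y_j(-se^l)$ converge to a compactly supported probability measure $\nu_j$. This limit does not depend on $s$, because changing $s$ only shifts $l$. Thus
\[
m=\sum_j(c_j-\Delta_y)^{-1}(n_j*\nu_j).
\]
Outside a large disc, $m$ is therefore a sum of positive eigenfunctions of $\Delta_y$, whose eigenvalues are exactly the incoming speeds. The same is true for the outgoing speeds. Eigenfunctions with distinct eigenvalues are linearly independent, so the two sets coincide.
\end{proof}

\section{Dynamics of solutions with elastic profiles}\label{S5}

This section is devoted to the following result.

\begin{proposition}\label{dyn}
Let $u$ be as in Lemma \ref{cauchy}, with $H^1$ norm at most $K$. If all the profiles given by Lemma \ref{prof} are elastic, then $u$ resolves at $+\infty$.
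\end{proposition}

\subsection{Monotonicity}
After decreasing $\beta$, there are $t_*$ and $C$ with the following property. Each point of $Z(u)$ with $t\ge t_*$ has a successor and a predecessor in $Z(u)$, the increments satisfying
\[
1\le\Delta t\le C,\qquad\beta\Delta t\le\Delta x\le C .
\]
Indeed, a sequence of exceptional points would produce a profile that violates Corollary \ref{right} and Lemma \ref{track}. We call \emph{chains} the sequences of points obtained in this way. In particular, $x\ge\beta t-C$ on $Z(u)$ for $t\ge t_*$.

Let $\psi(x)=\frac2\pi\arctan e^{x/L}$ with $L^2=8/\beta$, so that $|\psi''|\le\psi'/L$ and $|\psi'''|\le\frac\beta8\psi'$. A \emph{wall} is a Lipschitz function $b(t)$ with $\beta/4\le b'\le C$. Let $d(t)$ be the distance in the variable $x$ from $b(t)$ to the slice of $Z(u)$ at time $t$. With $\psi$ evaluated at $x-b(t)$, set
\[
M_b=\int\psi u^2,\qquad H_b=\int\psi\Big(\frac12|\nabla u|^2-G(u)\Big).
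\]
Integrations by parts, justified by mollification, give
\begin{align*}
M_b'={}&\int(\psi'''-b'\psi')u^2-\int\psi'\big(3u_x^2+|\nabla_yu|^2\big)+2\int\psi'\big(uF-G(u)\big),\\
H_b'={}&\frac12\int(\psi'''-b'\psi')|\nabla u|^2-\frac12\int\psi'\big(3|\nabla u_x|^2+|\nabla\nabla_yu|^2\big)\\
&-\int\psi'\Big(F(\Delta u+u_{xx})+\frac12F^2-b'G(u)\Big)-\int\psi''Fu_x .
\end{align*}
The functions $F$ and $G(u)$ are supported in $Z(u)$. By Young's inequality, there is $\nu>0$ such that
\begin{equation}\label{mono}
\begin{aligned}
M_b'+\nu\int\psi'(u^2+|\nabla u|^2)&\le Ce^{-d/L},\\
H_b'+\nu\int\psi'(|\nabla u|^2+|\nabla^2u|^2)&\le Ce^{-d/L}.
\end{aligned}
\end{equation}
For free waves, the same inequalities hold with $G=0$ and with no error term.

In the setting of Lemma \ref{prof}, weak convergence gives, for any wall $b$ (which may depend on $n$),
\begin{equation}\label{pyth}
M_b(t_n)=\sum_j\int\psi\big(x+x_n^j-b(t_n)\big)w^j(0)^2+\int\psi\big(x-b(t_n)\big)r_n(0)^2+o(1).
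\end{equation}
The same expansion holds for $H_b$, with $\frac12|\nabla r_n(0)|^2$ in the last term.

\begin{lemma}\label{free}
In Lemma \ref{prof}, $\|r_n(t)-U(t)r_n(0)\|_{H^1}\to0$ uniformly for bounded $t$.
\end{lemma}

\begin{proof}
By \eqref{mono}, $u$ is bounded in $L^2_tH^2_z$ on unit space-time cubes. Interpolating with the uniform convergence, we see that $r_n(\cdot,\cdot+z_n^j)\to0$ in $L^2_{\rm loc}H^1_{\rm loc}$. For bounded $t$ and large $n$, the function $f(u(t_n+t))-\sum_jf(w^j(t,\cdot-z_n^j))$ is supported in balls of fixed radius around the $z_n^j$. It therefore tends to zero in $L^2_tH^1_z$, and we conclude by \eqref{kato}.
\end{proof}

We shall often \emph{shift} a sequence $t_n$ to $t_n+T_n$, where $T_n\to+\infty$ or $T_n\to-\infty$ slowly enough. By a diagonal argument, the new profiles are the outgoing or incoming solitons of the $w^j$. They are located at $z_n^j+cT_ne_1+o(T_n)$, where $c$ is their speed. The new remainder is $U(T_n)r_n(0)+o(1)$ in $H^1$. At intermediate times, each $w^j$ is either still a profile or already replaced by its solitons. In all cases, the total mass, the total energy and the set of speeds of the profiles are unchanged.

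Given $t_n\to\infty$ and $b_n\in\R$, we say that a profile is \emph{ahead} of $b_n$ if $x_n^j-b_n$ is bounded below. Let $\mu(t_n,b_n)$ be the total mass of these profiles. We call $(t_n,b_n)$ \emph{clean} if
\[
\int\psi(x-b_n)\big(r_n(0)^2+|\nabla r_n(0)|^2\big)\to0 .
\]
Neither notion is affected by a bounded change of $b_n$. Let $\mu_*\in[\mu_0,\infty]$ be the infimum of $\mu(t_n,x_n^j)$ over all sequences $(t_n,x_n^j)$ that are located at a profile and are not clean. Our aim is to prove that $\mu_*=\infty$.

\subsection{Fronts}
A \emph{front} consists of closed intervals $I_n$, possibly unbounded, with $\inf I_n\to\infty$, and of affine walls $b_n$ of slope $\beta/2$. We require that the distance in the $(t,x)$-plane between the graph of $b_n|_{I_n}$ and the projection of $Z(u)$ tends to infinity. Chains cannot cross such a wall, and they move faster than it. Hence
\begin{equation}\label{err}
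\int_{I_n}e^{-d(t)/L}dt\to0 .
\end{equation}
The \emph{front profiles} at $\tau_n\in I_n$ are those ahead of $b_n(\tau_n)$.

\begin{lemma}\label{front}
Consider a front such that $\mu(\tau_n,b_n(\tau_n))<\mu_*$ for some $\tau_n\in I_n$. Along a subsequence, the following holds.
\begin{itemize}
\item[(i)] The total mass and the total energy of the front profiles are the same for all choices of $\tau_n\in I_n$.
\item[(ii)] If the $I_n$ are unbounded, there are $s_n\in I_n$ and $c_1,\dots,c_N$ such that, for every choice of $\tau_n\ge s_n$, the front profiles are $N$ solitons with these speeds.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: choice of a starting point.} Consider all sequences of times in $I_n$, along all subsequences, whose front profiles have total mass less than $\mu_*$. Choose one for which these profiles have the largest possible number of distinct speeds. We propagate forward from this sequence. The backward argument is the same, because \eqref{mono} will be used only between two times of the kind called interior below.

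If the sequence is at a bounded distance from $\sup I_n$, there is nothing to prove. Otherwise we shift it forward to times $s_n$. The front profiles at $s_n$ are solitons of speeds $c_1,\dots,c_N$, which we label by decreasing $x$. Any two of them with different speeds are at a distance in $x$ that tends to infinity. We call $(c_1,\dots,c_N)$ the \emph{word}, and a maximal run of equal letters a \emph{block}.

\smallskip\noindent\emph{Step 2: following the solitons.} Fix $\delta>0$ such that $10\delta$ is less than $\beta$ and less than every nonzero $|c_i-c_j|$. We also take $\delta$ so small that changing each $c_j$ by at most $\delta$ keeps $\sum M(Q_{c_j})$ below $\mu_*$. Let $\ve>0$ be small, depending on $\delta$ and on the word.

Let $t_n\le\sup I_n$ be maximal such that, for each $t\in[s_n,t_n]$, there are points $z_j(t)=(x_j(t),y_j(t))$ ahead of the wall with
\begin{equation}\label{star}
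\begin{gathered}
\Big\|u(t)-\sum_jQ_{c_j}(\cdot-z_j(t))\Big\|_{L^\infty(x>b_n(t))}\le\ve,\\
|z_i-z_j|\ge1/\ve\ \ (i\ne j),\qquad x_i-x_j\ge1/\ve\ \ (i<j,\ c_i\ne c_j).
\end{gathered}
\end{equation}
These points are determined up to distance $1$ and up to relabeling inside blocks. By uniform continuity of $u$, we may arrange that $|z_j(t)-z_j(t')|\lesssim1+|t-t'|$.

Let $\tau_n\in[s_n,t_n]$. If $\tau_n-s_n$ is bounded, the front profiles at $\tau_n$ are the solitons $Q_{c_j}$. Otherwise each front profile $w$ satisfies \eqref{star}, with a subset of the indices, for all $t\le0$. Every soliton is radially decreasing with height greater than $a$. Hence the incoming solitons of $w$ are in bijection with these indices. Testing \eqref{E} against a fixed function shows that their speeds $c_j'$ satisfy $|c_j'-c_j|\le\delta$.

So the total mass of the front profiles at $\tau_n$ is less than $\mu_*$. By the maximality in Step 1,
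\begin{equation}\label{same}
c_i'=c_j'\iff c_i=c_j .
\end{equation}

Call $(\tau_n)$ \emph{interior} if $t_n-\tau_n\to\infty$. In that case $w$ satisfies \eqref{star} for all times, so solitons of different speeds keep their order in $x$. But in an elastic solution with two speeds, this order is reversed between $-\infty$ and $+\infty$. Therefore, at interior times, all front profiles are solitons. By compactness, there are $T$ and $T'$ such that, for large $n$,
\begin{equation}\label{vel}
|x_j(t+T)-x_j(t)-c_jT|\le2\delta T\qquad(s_n\le t\le t_n-T').
\end{equation}

\smallskip\noindent\emph{Step 3: the speeds do not change.} Let $l$ be the last index of a block. Define the gap $g=\min_{j\le l}x_j-\max_{j>l}x_j$ if $l<N$, and $g=\min_jx_j-b_n$ if $l=N$. By \eqref{vel}, up to a bounded error, $g$ is monotone with slope at least $3\delta$ in absolute value. Since $g>0$ and $g(s_n)\to\infty$, it tends to infinity along every interior sequence.

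Let $\tau_n<\tau_n'$ be interior, and let $\tilde x$ be the piecewise affine interpolation of $\min_{j\le l}x_j$ with step $T$. For large $R$, consider the wall
\[
b(t)=\tilde x(t)-R-\delta\dist(t,\{\tau_n,\tau_n'\}),\qquad t\in[\tau_n,\tau_n'] .
\]
For large $n$ it satisfies $d(t)\ge R-C+\delta\dist(t,\{\tau_n,\tau'_n\})$, with $C$ independent of $R$ and $n$. The sequences $(\tau_n,b(\tau_n))$ and $(\tau_n',b(\tau_n'))$ are clean, because the mass ahead of them is less than $\mu_*$. Integrate \eqref{mono}, use \eqref{pyth}, let $n\to\infty$ and then $R\to\infty$. We find that
\begin{equation}\label{both}
\sum_{j\le l}M(Q_{c_j'})\ \text{ and }\ \sum_{j\le l}H(Q_{c_j'})\ \text{ do not increase from $(\tau_n)$ to $(\tau_n')$.}
\end{equation}

We now prove, by induction on the blocks, that $c_j'=c_j$ for every interior sequence. Assume this for the blocks that precede the block of $l$. By \eqref{same} and \eqref{both}, the quantities $M(Q_{c_l'})$ and $H(Q_{c_l'})$ are both nonincreasing.

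Suppose that $c_l'\ne c_l$ for some interior sequence. Fix a smooth bump function $\phi\ge0$, and consider the quotient
\[
\frac{\int(\Delta u+f(u))(t)\,\phi(\cdot-z_l(t))}{\int u(t)\,\phi(\cdot-z_l(t))} .
\]
Along any interior sequence, it converges to the speed of the $l$-th soliton. In particular, up to the given sequence, its increments over unit times tend to zero uniformly. So every value between $c_l$ and $c_l'$ is the speed of the $l$-th soliton for some interior sequence. By (H2), these values contain a compact interval on which $\frac d{dc}M(Q_c)\ne0$. By \eqref{HM}, the variations of $M(Q_c)$ and $H(Q_c)$ between its endpoints are nonzero and have opposite signs. This is a contradiction.

\smallskip\noindent\emph{Step 4: there are finitely many crossings.} If $t_n=\infty$, we are done. Otherwise, shifting $t_n$ backward shows that the incoming solitons of the front profiles at $t_n$ are exactly the $Q_{c_j}$. So the total mass, the total energy and the set of speeds are constant up to $t_n$. If $\sup I_n-t_n$ is bounded, we are done again.

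In the remaining case, $x_i(t_n)-x_j(t_n)$ is bounded for some pair with $c_i\ne c_j$. If not, each front profile at $t_n$ would have a single speed and would be a soliton. Then \eqref{star} would persist beyond $t_n$.

Group the front profiles at $t_n$ whose mutual distances in $x$ are bounded, and shift $t_n$ forward. Before the shift, each group occupies consecutive letters of the word, in nondecreasing order. After the shift it has the same set of letters, in nonincreasing order. Groups with a single speed are unchanged, and at least one group has two speeds. Hence the new word is strictly larger in the lexicographic order.

We now repeat Steps 2 to 4 from the shifted sequence, which has the same set of speeds and the same total mass. The words have length at most $K^2/\mu_0$, and their letters belong to a fixed finite set. The process therefore stops after finitely many repetitions. This proves (i) and (ii).
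\end{proof}

\subsection{No radiation remains between the solitons}
\begin{lemma}\label{clean}
We have $\mu_*=\infty$.
\end{lemma}

\begin{proof}
Suppose not, and take a sequence $(t_n,x_n^j)$ that is not clean and has $\mu(t_n,x_n^j)<\mu_*+\mu_0$. Let $b_n(t)=x_n^j+\frac\beta2(t-t_n)$. For a decomposition with remainder $r$ at a time $t$, put
\[
\mathcal R_n(t)=\int\psi(x-b_n(t))\Big(r^2+\frac12|\nabla r|^2\Big).
\]
We may assume that $\mathcal R_n(t_n)\ge\delta_0>0$.

Shift $t_n$ backward to $t_n'$. By Lemma \ref{free} and the monotonicity for free waves,
\begin{equation}\label{low}
\mathcal R_n(t_n')\ge\delta_0-o(1).
\end{equation}
At $t_n'$, all profiles are at an unbounded distance from the wall. The solitons that come from $w^j$ are behind it, since their speeds are at least $\beta$. Hence $\mu(t_n',b_n(t_n'))<\mu_*$.

We follow the wall backward in time. The chains that are behind it at $t_n'$ move away from it linearly. Also $b_n(t_*)\to+\infty$, because $x_n^j\ge\beta t_n-C$. If no profile is ahead of the wall at $t_n'$, then integrating \eqref{mono} over $[t_*,t_n']$ gives $(M_{b_n}+H_{b_n})(t_n')\le o(1)$. This contradicts \eqref{pyth} and \eqref{low}.

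Otherwise, some chain crosses the wall between $t_*$ and $t_n'$. Fix $C_1$ much larger than the steps of the chains. Let $s_n$ be the last time before $t_n'$ at which $d\le C_1$. Then $s_n\to\infty$ and $t_n'-s_n\to\infty$, and some profile at $s_n$ is at a bounded distance in $x$ from the wall.

Shift $s_n$ forward to $s_n'$. The intervals $[s_n',t_n']$ and the walls $b_n$ form a front. Its profiles at $s_n'$ are the outgoing solitons of the profiles ahead of $b_n(s_n)$. By Lemma \ref{front}(i),
\[
\mu(s_n,b_n(s_n))=\mu(s_n',b_n(s_n'))=\mu(t_n',b_n(t_n'))<\mu_* .
\]
So $(s_n,b_n(s_n))$ is clean, and $\mathcal R_n(s_n')\to0$ by Lemma \ref{free}. The front profiles have the same total mass and energy at $s_n'$ and at $t_n'$. Thus \eqref{mono}, \eqref{pyth} and \eqref{err} give $\mathcal R_n(t_n')\to0$, contrary to \eqref{low}.
\end{proof}

\subsection{Proof of Proposition \ref{dyn}}
Apply Lemma \ref{front}(ii) with $I_n=[n,\infty)$ and $b_n(t)=\beta t/2$. Every profile is ahead of this wall. Hence there are $c_1,\dots,c_N$ such that, along every sequence of times tending to infinity, the profiles are $N$ solitons with these speeds. If $N=0$, then $F=0$ for large $t$ and we are done.

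Otherwise, by Lemma \ref{prof}, there are $\rho_j(t)=(x_j(t),y_j(t))$ with $|\rho_i-\rho_j|\to\infty$ such that
\[
r(t)=u(t)-\sum_jQ_{c_j}(\cdot-\rho_j(t))\to0\quad\text{in }L^\infty .
\]
We can label them so that $\rho_j(t+h)-\rho_j(t)\to c_jhe_1$ uniformly for $|h|\le1$. After mollification, $\rho_j\in C^1$ and $\rho_j'\to c_je_1$.

\smallskip\noindent\emph{Convergence on the right.} Let $s$ and $R$ be large, and use for $t\ge s$ the wall $b(t)=\min_jx_j(s)-R+\frac\beta4(t-s)$. By Lemma \ref{clean}, $\int\psi(x-b(s))(r^2+|\nabla r|^2)(s)\to0$ as $s\to\infty$, for each $R$. The errors in \eqref{mono} have total integral $O(e^{-R/L})$, and $b(t)\le\beta t/2$ for large $t$. Use \eqref{pyth}, and let $t$, $s$ and $R$ tend to infinity in this order. We obtain
\begin{equation}\label{rt}
\int\psi(x-\beta t/2)\big(r^2+|\nabla r|^2\big)(t)\to0 .
\end{equation}

\smallskip\noindent\emph{Scattering on the left.} From now on $\psi$ is evaluated at $x-\beta t/2$, and $\chi=1-\psi$. Let $g$ be $u$ or one of its first spatial derivatives. Then $\partial_tg+\partial_x\Delta g=-\partial_x\tilde F$, where $\tilde F$ is supported in $Z(u)$ and $|\tilde F|\lesssim|g|$. For large $t$ we have $\chi\lesssim\psi'$ on $Z(u)$. So for any free wave $\phi=U(t)\phi_0$, the polarized form of the identity for $M_b'$ gives
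\[
\Big|\frac d{dt}\int\chi g\phi\Big|\lesssim\int\psi'(|g|+|\nabla g|)(|\phi|+|\nabla\phi|).
\]
By \eqref{mono},
\[
\int_{t_*}^\infty\!\!\int\psi'(g^2+|\nabla g|^2)<\infty,\qquad\int_{t_*}^\infty\!\!\int\psi'(\phi^2+|\nabla\phi|^2)\lesssim\|\phi_0\|_{L^2}^2 .
\]
By the Cauchy-Schwarz inequality and duality, $U(-t)(\chi g)(t)$ is Cauchy in $L^2$. Moreover, $\psi'u\to0$ in $L^2$ by \eqref{rt}. Hence $U(-t)(\chi u)(t)$ converges in $H^1$ to some $u_+$. Finally, \eqref{rt} shows that $\psi u-\sum_jQ_{c_j}(\cdot-\rho_j)\to0$ in $H^1$. Adding $\chi u$ and $\psi u$ gives \eqref{res}. \qed

\section{Proof of the main results}\label{S6}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix $K$ and let $w\in\N\setminus\{0\}$. We argue by induction on the integer part of $M(w)/\mu_0$. If $w$ is a soliton, there is nothing to prove.

Otherwise $X^+(t)-X^-(t)\gtrsim|t|$, by Proposition \ref{speeds}(i). By Lemma \ref{decay}, $w\in C(\R:H^2)$. Along any sequence $t_n\to+\infty$ it has at least two profiles, so each of them has mass at most $M(w)-\mu_0$. In particular, this case does not occur when $M(w)<2\mu_0$. The profiles are elastic by the induction hypothesis, and $w$ resolves at $+\infty$ by Proposition \ref{dyn}. By symmetry, it resolves at $-\infty$.

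In \eqref{res}, $u_+$ is the weak limit of $U(-t)u(t)$. The radiation terms of $w$ therefore vanish. By Proposition \ref{speeds}(ii), the two sets of speeds agree. They have at least two elements because $X^+-X^-$ grows linearly. Thus $w$ is elastic.

Finally, suppose that the orbit of $w$ is precompact in $L^2$ up to translations. Then $w$ is nonradiating, since translates of $U(t)\phi$ tend weakly to zero for every $\phi\in L^2$. It cannot contain two solitons that move apart, so it is a soliton.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The solution is global and bounded in $H^1$ by Lemma \ref{cauchy}. Its profiles are nonradiating by Lemma \ref{prof}, hence elastic by Theorem \ref{T2}. Proposition \ref{dyn} gives \eqref{res}.
\end{proof}

\appendix
\section{Verification of (H2)}\label{A}

\begin{proposition}
Assume (H1). Suppose that $f$ is positive and real analytic on $(a,\infty)$, and that $sf'(s)/f(s)$ is nonincreasing there, with a limit greater than $1$. Then (H2) holds, with $c\in(0,\infty)$.
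\end{proposition}

For \eqref{fa} we have $sf_a'/f_a=2+as/(s-a)^2$, so the proposition applies.

\begin{proof}
Existence for each $c>0$ follows from \cite{BL}. For uniqueness we use McLeod's theorem \cite{Mc}; see \cite{Fr} and \cite[Section 2]{LR} for the nondegeneracy statement. It reads as follows. Let $g\in C^1[0,\infty)$ satisfy $g(0)=0>g'(0)$, $g<0$ on $(0,\alpha)$, $g>0$ on $(\alpha,\infty)$ and $g'(\alpha)>0$. Assume that for each $S>\alpha$ there is $\lambda(S)>1$, continuous in $S$, such that $sg'-\lambda g$ is nonnegative on $(0,S)$ and nonpositive on $(S,\infty)$. Then $\Delta Q+g(Q)=0$ has at most one positive radial decaying solution, and $\Delta+g'(Q)$ has no radial kernel in $L^2$.

Take $g(s)=f(s)-cs$. On $(a,\infty)$, the quotient $f(s)/s$ increases from $0$ to $\infty$ with positive derivative, and this defines $\alpha$. For $s<\alpha$ and $\lambda>1$, we have $sg'-\lambda g=(sf'-f)+(1-\lambda)g\ge0$. On $(\alpha,\infty)$, the function
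\[
\frac{sg'}g=1+\frac{sf'/f-1}{1-cs/f}
\]
is decreasing and greater than $1$. So $\lambda(S)=Sg'(S)/g(S)$ is admissible. By the implicit function theorem, $c\mapsto Q_c$ is $C^1$.

Next we show that $M(Q_c)$ is analytic in $c$. Solve the radial equation with $Q(0)=\gamma$, for $\gamma$ near $Q_c(0)$, up to the radius $\varrho$ at which $Q=a$. Near $r=0$ the solution is analytic in $(\gamma,c)$. Further out we take $Q$ as the independent variable; the resulting system is analytic in its unknowns $(r,Q')$ and in $c$. Hence $\varrho$, $Q'(\varrho)$ and $\int_{|z|<\varrho}Q^2$ are analytic in $(\gamma,c)$.

For $r>\varrho$, the decaying solution is $a\varrho e^{-\sqrt c(r-\varrho)}/r$, and its mass is $2\pi a^2\varrho^2/\sqrt c$. The matching condition $Q'(\varrho)+a(\sqrt c+1/\varrho)=0$ is analytic. Its derivative in $\gamma$ is nonzero, for otherwise $\partial_\gamma Q$ would be a radial element of the kernel. Thus $Q_c(0)$ and $M(Q_c)$ are analytic in $c$.

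It remains to see that $M(Q_c)$ is not constant. Let $h=(Q_c-a)_+$. Since $f(Q_c)\lesssim Q_ch$, we have
\[
\|\nabla h\|_{L^2}^2\lesssim\int Q_ch^2\lesssim\big(\varrho M(Q_c)\big)^{1/2}\|\nabla h\|_{L^2}^2 .
\]
So $\varrho M(Q_c)\gtrsim1$. Together with $M(Q_c)\gtrsim\varrho^2/\sqrt c$, this gives $M(Q_c)\gtrsim c^{-1/6}$, which is unbounded as $c\to0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BL} H. Berestycki and P.-L. Lions, \emph{Nonlinear scalar field equations I}, Arch. Rational Mech. Anal. 82 (1983).
\bibitem{dB} A. de Bouard, \emph{Stability and instability of some nonlinear dispersive solitary waves in higher dimension}, Proc. Roy. Soc. Edinburgh Sect. A 126 (1996).
\bibitem{CHS} X. Chen, J. Holmer and S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.
\bibitem{Conf} \emph{Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences}, arXiv:2612.11685.
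\bibitem{CMPS} R. C\^ote, C. Mu\~noz, D. Pilod and G. Simpson, \emph{Asymptotic stability of high-dimensional Zakharov-Kuznetsov solitons}, Arch. Ration. Mech. Anal. 220 (2016).
\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. 27 (2017).
\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013).
\bibitem{ES} W. Eckhaus and P. Schuur, \emph{The emergence of solitons of the Korteweg-de Vries equation from arbitrary initial conditions}, Math. Methods Appl. Sci. 5 (1983).
\bibitem{FHRY} L. G. Farah, J. Holmer, S. Roudenko and K. Yang, \emph{Asymptotic stability of solitary waves of the 3D quadratic Zakharov-Kuznetsov equation}, Amer. J. Math. 145 (2023).
\bibitem{Fr} R. L. Frank, \emph{Ground states of semi-linear PDEs}, lecture notes, 2013.
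\bibitem{GGM} L. Gassot, P. G\'erard and P. D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin-Ono equation}, arXiv:2601.10488.
\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg, \emph{Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$}, Adv. Math. Suppl. Stud. 7A (1981).
\bibitem{He} S. Helgason, \emph{The Radon transform on Euclidean spaces, compact two-point homogeneous spaces and Grassmann manifolds}, Acta Math. 113 (1965).
\bibitem{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, North-Holland, 1990.
\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case}, Ann. PDE 9 (2023).
\bibitem{Ka} T. Kato, \emph{Growth properties of solutions of the reduced wave equation with a variable coefficient}, Comm. Pure Appl. Math. 12 (1959).
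\bibitem{KRS} C. Klein, S. Roudenko and N. Stoilov, \emph{Numerical study of soliton stability, resolution and interactions in the 3D Zakharov-Kuznetsov equation}, arXiv:2012.15225.
\bibitem{KK} A. Komech and E. Kopylova, \emph{Attractors of Hamilton nonlinear partial differential equations}, arXiv:1907.06998.
\bibitem{KV} P. Kuchment and B. Vainberg, \emph{On absence of embedded eigenvalues for Schr\"odinger operators with perturbed periodic potentials}, Comm. Partial Differential Equations 25 (2000).
\bibitem{LR} M. Lewin and S. Rota Nodari, \emph{The double-power nonlinear Schr\"odinger equation and its generalizations: uniqueness, non-degeneracy and applications}, arXiv:2006.02809.
\bibitem{LS} F. Linares and J.-C. Saut, \emph{The Cauchy problem for the 3D Zakharov-Kuznetsov equation}, Discrete Contin. Dyn. Syst. 24 (2009).
\bibitem{MM} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons for subcritical generalized KdV equations}, Arch. Ration. Mech. Anal. 157 (2001).
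\bibitem{MMT} Y. Martel, F. Merle and T.-P. Tsai, \emph{Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations}, Comm. Math. Phys. 231 (2002).
\bibitem{Mc} K. McLeod, \emph{Uniqueness of positive radial solutions of $\Delta u+f(u)=0$ in $\R^n$, II}, Trans. Amer. Math. Soc. 339 (1993).
\bibitem{MMPP} A. M\'endez, C. Mu\~noz, F. Poblete and J. C. Pozo, \emph{On local energy decay for large solutions of the Zakharov-Kuznetsov equation}, arXiv:2007.04918.
\bibitem{PV} D. Pilod and F. Valet, \emph{Asymptotic stability of a finite sum of solitary waves for the Zakharov-Kuznetsov equation}, arXiv:2312.17721.
\bibitem{Ru} W. Rudin, \emph{Lectures on the edge-of-the-wedge theorem}, CBMS 6, Amer. Math. Soc., 1971.
\bibitem{Tao} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007).
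\bibitem{ZK} V. E. Zakharov and E. A. Kuznetsov, \emph{On three-dimensional solitons}, Sov. Phys. JETP 39 (1974).
\end{thebibliography}

\end{document}
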